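\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\stm}[1]{\par\medskip{\bf #1.}}
\newcommand{\prf}[1]{\par\medskip{\sc #1.}}
\newcommand{\stp}[1]{\par\smallskip{\it #1.}}
\newcommand{\fin}{\hfill$\diamond$\par\medskip}

\begin{document}

\title{Exact Asymptotics of Unilateral Small Deviations\\
for the Fractional Brownian Sheet\\ and Related Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\footnotesize {\bf Abstract.}
Let $x(s)$, $s\in\R^d$, be a fractional Brownian sheet with arbitrary Hurst
indices, and let $p_T$ be the probability that $x\le1$ on $[0,T]^d$. The ratio
$\log p_T/(\log T)^d$ is known to converge. We prove that
$p_T=e^{-\cP(\log T)}(1+O(T^{-\varepsilon}))$, where $\cP$ is a polynomial of
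degree $d$ and $\varepsilon>0$. This follows from a theorem on stationary
Gaussian fields in which the covariance may change sign. The same theorem gives
$p_T=CT^{-\theta}(1+O(T^{-\varepsilon}))$ for the sheet in a cone, for
fractional Brownian motion with one- or multi-dimensional time, and for
integrated fractional Brownian motion, for every $0<H<1$.

\medskip\noindent{\it AMS Subject Classification.} 60G15, 60G18, 60G22, 60G60.

\medskip\noindent{\it Key words and phrases:} persistence, exact asymptotics,
fractional Brownian sheet, fractional Brownian motion, decay of correlations.\par}

\section{Introduction}

Let $x(s)$, $s\in\R^d$, be a centered self-similar Gaussian field with $x(0)=0$,
and let $\Delta\ni0$ be a compact set. We study the probability
\begin{equation}\label{pT}
p_T=P\{x(s)\le1,\ s\in T\cdot\Delta\},\qquad T\to\infty .
\end{equation}
Without a Markov structure, most results describe only the leading term of
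$\log p_T$, that is, its order $\psi_T$ and the decay exponent
$\theta=-\lim\log p_T/\psi_T$.

Our main example is the fractional Brownian sheet with indices
$H=(H_1,\dots,H_d)\in(0,1)^d$:
\begin{equation}\label{sheet}
Ex(s)x(s')=\prod_{i=1}^d\tfrac12\big(|s_i|^{2H_i}+|s_i'|^{2H_i}-|s_i-s_i'|^{2H_i}\big).
\end{equation}
Take $\Delta=[0,1]^d$. After the work of Cs\'aki, Khoshnevisan and Shi
\cite{CKS}, the order $\psi_T=(\log T)^d$ was found by Li and Shao \cite{LS}.
Molchan \cite[Theorem 2]{M08} proved that $\theta$ exists for $d=2$, $H_1=H_2$,
expressed it through the dual stationary field, and obtained an exponent with
$\psi_T=\log T$ for cones. In \cite{M21} he extended the first two results to all
$d$ and $H$. These theorems determine $p_T$ up to a factor $\exp(o(\log^dT))$.

Here we determine it up to a factor $1+O(T^{-\varepsilon})$, by showing that
$-\log p_T$ is a polynomial in $\log T$ plus $O(T^{-\varepsilon})$ (Theorem~2).
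For $d=2$ this reads
\[
p_T=C\,T^{-\beta}\exp(-\theta\log^2T)\,\big(1+O(T^{-\varepsilon})\big).
\]
To our knowledge this is new even for the Brownian sheet. As with $\theta$ in
\cite{M08,M21}, we prove that the coefficients exist but do not compute them.

The result also improves what is known for $d=1$, where $x$ is fractional
Brownian motion and $\theta=1-H$ \cite{M99}. For $H<1/2$, M\"onch \cite{Mo}
recently proved $p_T\sim CT^{H-1}$, with a representation of $C$. For $H>1/2$ the
best bounds we know, those of \cite{AGP}, differ by a factor $(\log T)^{1/(2H)}$.
We obtain $p_T=CT^{H-1}(1+O(T^{-\varepsilon}))$ for all $H$ (Proposition~2). For
integrated fractional Brownian motion we show that the logarithmic correction
suggested by simulations (see \cite[Section 4]{M08}) is absent (Proposition~3).

As in \cite{LS,M08}, we pass to the dual stationary field. In place of Slepian's
lemma we use the fact, proved below, that this field has exponentially decaying
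correlations after it is conditioned to stay under an arbitrary barrier. The tools
are the covariance representation of Helffer and Sj\"ostrand \cite{HS} and the
exponential weights of Combes and Thomas \cite{CT}. Both are standard in
statistical mechanics, as is the idea that mixing yields an expansion of the free
energy. The work here is to make the estimates uniform for hard barriers in
continuous time. For this we state them in terms of the covariance matrix and use
no information on the entries of its inverse.

\section{General results}

In this section $|t|$ is the maximum norm in $\R^d$, and $c,C$ are positive
constants that may change from line to line. Let $S$ be a compact metric space
(possibly a point) and $X=\R^d\times S$. A centered continuous Gaussian field
$\xi(y)$, $y=(t,\sigma)\in X$, is called {\it regular} if its covariance is a finite
or countable sum
\begin{equation}\label{K}
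K(y,y')=\sum_{\alpha\ge0}Y_\alpha(\sigma)Y_\alpha(\sigma')\,r_\alpha(t-t'),\qquad
r_\alpha(t)=\int e^{i\lambda\cdot t}f_\alpha(\lambda)\,d\lambda ,
\end{equation}
with the following properties. The $Y_\alpha$ are real and $Y_0\equiv1$. The
$f_\alpha$ are positive, even and integrable. For some $\eta_0,M>0$ independent of
$\alpha$, each $f_\alpha$ extends holomorphically and without zeros to
$\{\zeta\in\mathbb C^d:|\operatorname{Im}\zeta|<\eta_0\}$, and there
\begin{equation}\label{reg}
|\partial_jf_\alpha(\zeta)|\le M|f_\alpha(\zeta)|,\qquad j=1,\dots,d.
\end{equation}
A regular field is stationary in $t$. The form (\ref{K}), (\ref{reg}) is
preserved under tensor products of covariances and under restriction to a closed
subset of $S$.

Let $\Pi=\{t:n_j\cdot t\le b_j\text{ for all }j\}$ be a bounded polytope, given by
finitely many inequalities with $n_j\ne0$. To each inequality we attach a profile
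$g_j:\R\times S\to[0,\infty]$ such that
\begin{equation}\label{g}
g_j(r,\sigma)\le Ce^{cr}\quad(r\le0),\qquad g_j(r,\sigma)\ge cr\quad(r\ge C).
\end{equation}
For a level $\ell\in\R$ put
\begin{equation}\label{uL}
u_L(t,\sigma)=\ell+\max_jg_j(n_j\cdot t-Lb_j,\sigma).
\end{equation}

\stm{Theorem 1} {\it Let $\xi$ be regular and let $\Pi$ have dimension $k\ge1$.
There are $\varepsilon>0$ and a polynomial $\cP$ of degree $k$, with positive
leading coefficient, such that
\begin{equation}\label{main}
-\log P\{\xi\le u_L\text{ on }X\}=\cP(L)+O(e^{-\varepsilon L}),\qquad L\to\infty .
\end{equation}
If $k=d$, the leading coefficient is $\kappa\operatorname{vol}\Pi$, where
$\kappa\in(0,\infty)$ depends only on $\xi$ and $\ell$.}

\stp{Remark} The {\it wall at $r_0\ge0$} is the profile equal to $0$ for
$r\le r_0$ and to $\infty$ for $r>r_0$. If all profiles are walls at $0$, the
event in (\ref{main}) is $\{\xi\le\ell$ on $L\Pi\times S\}$. The profile $e^r$
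will account for the level $1$ in (\ref{pT}). No sign condition is imposed on $K$.
For stationary processes on the line, existence of the exponent without such a
condition was proved in \cite{FFM}.

\medskip
The proof rests on a locality property. A {\it barrier} is a function
$u:X\to(-\infty,\infty]$, and its {\it support} is $\{u<\infty\}$. To restrict a
barrier to a set means to make it infinite off that set. Let $\cB_a$ be the class
of barriers $u\ge-a$ with bounded support. Put
\[
\Phi(u)=-\log P\{\xi\le u\},\qquad \Phi(v\mid u)=\Phi(u\wedge v)-\Phi(u).
\]
By Lemma~2 below, $\Phi$ is finite on $\cB_a$. Two barriers are
{\it $\delta$-close} on a set if $u\le u'+\delta$ and $u'\le u+\delta$ there. The
sets $Q_z=(z+[0,1)^d)\times S$, $z\in\mathbb Z^d$, are called {\it cells}.

\stm{Proposition 1} {\it Let $\xi$ be regular and $a\ge1$. There are constants
$c,C$, depending only on $\xi$ and $a$, such that the following holds for all
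$u,u',v,v'\in\cB_a$ with $v,v'$ supported in the same cell $Q_z$.

{\rm(a)} $0\le\Phi(v\mid u)\le C\exp(-\inf v)$.

{\rm(b)} Let $\delta\ge0$ and $R\ge1$. If $v,v'$ are $\delta$-close, and $u,u'$
are $\delta$-close on the cells $Q_{z'}$ with $|z'-z|\le R$, then}
\[
|\Phi(v\mid u)-\Phi(v'\mid u')|\le C(\delta R^d+e^{-cR}).
\]

We first deduce the theorem and then prove the proposition.

\prf{Proof of Theorem 1} Write $F(L)=\Phi(u_L)$. Let $\tau_1,\dots,\tau_q$ be the
vertices of $\Pi$ and $\beta_{ij}=b_j-n_j\cdot\tau_i\ge0$. For $h\in[0,1]^q$ put
\begin{equation}\label{uLh}
u_{L,h}(t,\sigma)=\ell+\max_jg_j\Big(n_j\cdot t-Lb_j-\sum_ih_i\beta_{ij},\ \sigma\Big).
\end{equation}
This equals $u_{L+\sum h_i}(t+\sum h_i\tau_i,\sigma)$. By stationarity,
\begin{equation}\label{shift}
\Phi(u_{L,h})=F(L+h_1+\dots+h_q).
\end{equation}

\stp{Step 1: decomposition into cells}
Given $L$, enumerate the cells, taking first those with $\dist(z,L\Pi)\le L$ in
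lexicographic order, and then the others. For a barrier $u\ge\ell$ let
$e_z(u)=\Phi(u_z\mid u_{<z})$, where $u_z$ and $u_{<z}$ are the restrictions of
$u$ to $Q_z$ and to the preceding cells. Then $\Phi(u)=\sum_ze_z(u)$.

Hoffman's inequality \cite{Ho} states that
$\max_j(n_j\cdot t-b_j)_+\ge c\dist(t,\Pi)$. After scaling, it gives with
(\ref{g}) that $u_{L,h}(t,\sigma)\ge c\dist(t,L\Pi)-C$. By Proposition~1(a),
\begin{equation}\label{far}
0\le e_z(u_{L,h})\le Ce^{-c\dist(z,L\Pi)} .
\end{equation}
As $L\Pi$ is covered by $CL^k$ unit cubes, $0\le F(L)\le CL^k$ for $L\ge1$.

\stp{Step 2: finite differences}
Let $D_hF(L)=F(L+h)-F(L)$. We claim that, for large $L$ and uniformly in
$h\in[0,1]^q$,
\begin{equation}\label{diff}
|D_{h_1}\cdots D_{h_q}F(L)|\le Ce^{-\varepsilon L}.
\end{equation}
By (\ref{shift}), this difference equals
\begin{equation}\label{alt}
\sum_z\ \sum_{\omega\in\{0,1\}^q}(-1)^{q-\sum\omega_i}\,
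e_z\big(u_{L,(\omega_1h_1,\dots,\omega_qh_q)}\big).
\end{equation}
Fix a small $c_0>0$. By (\ref{far}), the cells with $\dist(z,L\Pi)>c_0L$
contribute $O(e^{-cL})$ in total.

For each of the remaining $O(L^d)$ cells choose $t^*\in\Pi$ with
$|z-Lt^*|\le c_0L$. Write $t^*$ as a convex combination of vertices, and let
$\tau_i$ have weight at least $1/q$. Then $b_j-n_j\cdot t^*\ge\beta_{ij}/q$ for
all $j$. If $c_0$ is small enough (depending only on the $n_j,b_j$) and $L$ is
large, it follows that on the cells $Q_{z'}$ with $|z'-z|\le c_0L$,
\[
n_j\cdot t-Lb_j\le-cL\qquad\text{whenever }\beta_{ij}>0 .
\]
On these cells, the terms of the maximum (\ref{uLh}) with $\beta_{ij}>0$
therefore lie in $[0,Ce^{-cL}]$. The other terms are nonnegative and do not
involve $h_i$. So two barriers in (\ref{alt}) that differ only in $\omega_i$ are
$Ce^{-cL}$-close there. Pair the terms accordingly and apply Proposition~1(b) with
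$R=c_0L$. The inner sum in (\ref{alt}) is then $O(e^{-cL})$, and (\ref{diff})
follows.

\stm{Lemma 1} {\it A locally bounded function $F$ satisfying {\rm(\ref{diff})} is
the sum of a polynomial and $O(e^{-\varepsilon L})$.}

\prf{Proof of Lemma 1} We use induction on $q$, the case $q=0$ being trivial. By
(\ref{diff}), the function $D_{h_1}\cdots D_{h_{q-1}}F$ has oscillation
$O(e^{-\varepsilon L})$ on $[L,L+1]$. Hence it equals
$A(h_1,\dots,h_{q-1})+O(e^{-\varepsilon L})$ uniformly in $h$, with a bounded
function $A$. The identity $D_{h+h'}F(L)=D_hF(L+h')+D_{h'}F(L)$ shows that $A$ is
additive in each variable. So $A=A_0h_1\cdots h_{q-1}$. Then
$F(L)-A_0L^{q-1}/(q-1)!$ satisfies (\ref{diff}) with $q-1$ in place of $q$.\fin

Lemma~1 and the bound $F\le CL^k$ give (\ref{main}) with $\deg\cP\le k$.

\stp{Step 3: the degree is $k$}
Fix $\sigma\in S$ and let $\varsigma^2=E\xi^2(0,\sigma)\ge r_0(0)>0$. By
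(\ref{g}), $u_L\le C_0$ on $L\Pi\times S$ for some $C_0>0$. Choose $\delta>0$ with
\[
\vartheta:=\Big(\frac{1+\delta}{1-\delta}\Big)^{1/2}P\{\xi(0,\sigma)\le C_0\}<1 .
\]
The covariance $K$ decays exponentially, by (\ref{dec}) below. So for large $L$ we
can choose $n\ge cL^k$ points $t^{(i)}\in L\Pi$, far enough apart that the
covariance matrix of the $\xi(t^{(i)},\sigma)$ has its spectrum in
$[(1-\delta)\varsigma^2,(1+\delta)\varsigma^2]$. Their joint density is at most
$(\frac{1+\delta}{1-\delta})^{n/2}$ times that of independent centered Gaussian
variables of variance $(1+\delta)\varsigma^2$. Hence $e^{-F(L)}\le\vartheta^n$,
that is, $F(L)\ge cL^k$.

\stp{Step 4: the leading coefficient for $k=d$}
Let $v$ be the restriction of the constant $\ell$ to $Q_0$. Let $w_R$ be its
restriction to the cells $Q_z$, $|z|\le R$, that precede $Q_0$ lexicographically.
By Proposition~1(b), the limit $\kappa=\lim_{R\to\infty}\Phi(v\mid w_R)$ exists.
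Suppose $z\in L\Pi$ is at distance at least $3\sqrt L$ from the boundary. Then
$u_L$ is $Ce^{-c\sqrt L}$-close to $\ell$ on the cells within $\sqrt L$ of $z$. By
stationarity and Proposition~1(b), $e_z(u_L)=\kappa+o(1)$ uniformly in such $z$.
By (\ref{far}), the other cells contribute $O(L^{d-1/2})$. Thus
$F(L)/L^d\to\kappa\operatorname{vol}\Pi$, and $\kappa>0$ by Step~3.\fin

We turn to Proposition~1 and begin with the consequence of (\ref{reg}) on which
it depends. Put $K_0=\max_yK(y,y)$ and $\gamma=\min(\eta_0/2,1/(3M))$. If
$\eta\in\R^d$ is parallel to a coordinate axis and $|\eta|\le\gamma$, then
\[
|f_\alpha(\lambda+i\eta)-f_\alpha(\lambda)|\le(e^{1/3}-1)f_\alpha(\lambda)
\le\tfrac12f_\alpha(\lambda).
\]
This bound and the integrability of $f_\alpha$ justify a shift of the contour,
which gives
$e^{\eta\cdot t}r_\alpha(t)=\int e^{i\lambda\cdot t}f_\alpha(\lambda+i\eta)\,d\lambda$.
In particular,
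\begin{equation}\label{dec}
|r_\alpha(t)|\le\tfrac32r_\alpha(0)e^{-\gamma|t|},\qquad
|K(y,y')|\le\tfrac32K_0e^{-\gamma|t-t'|}.
\end{equation}

Let $\Lambda\subset X$ be finite, and regard $K$ as a matrix indexed by $\Lambda$.
For $m\in\R^\Lambda$ put $\|m\|^2=\langle m,Km\rangle$, so that
$\|m\|\le\sqrt{K_0}\sum_y|m_y|$. Let $\rho$ be the diagonal matrix with entries
$\rho_y=e^{\eta\cdot t}$, and let $K^\rho=\rho K\rho^{-1}$. With
$\widehat m_\alpha(\lambda)=\sum_ym_yY_\alpha(\sigma)e^{i\lambda\cdot t}$ we have
\[
\langle m,(K^\rho-K)m'\rangle=\sum_\alpha\int\widehat m_\alpha(\lambda)
\overline{\widehat{m'}_\alpha(\lambda)}\,
\big(f_\alpha(\lambda+i\eta)-f_\alpha(\lambda)\big)\,d\lambda .
\]
The Cauchy--Schwarz inequality now gives, for every $\Lambda$,
\begin{equation}\label{key}
|\langle m,(K^\rho-K)m'\rangle|\le\tfrac12\|m\|\,\|m'\| .
\end{equation}

\stm{Lemma 2} {\it Let $a,R\ge1$. If $u\in\cB_a$ is supported in a translate of
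$[-R,R]^d\times S$, then $\Phi(u)\le Ca^2R^{3d}$, where $C$ depends only on $\xi$.}

\prf{Proof} By stationarity we may take the set to be $B=[-R,R]^d\times S$. By
(\ref{dec}), $r_0$ is integrable, and $\int r_0=(2\pi)^df_0(0)>0$. So for a large
constant $R_0$ the function
\[
\varphi(t,\sigma)=\int_{|t'|\le R+R_0}r_0(t-t')\,dt'
\]
is at least $c$ on $B$. It lies in the reproducing kernel space of $r_0$, with
squared norm at most $CR^d$. Since $K-r_0$ is nonnegative definite, the same is
true in the reproducing kernel space of $\xi$.

Covering $B$ by cells gives $E\sup_B|\xi|\le C_1R^d$. Hence the symmetric set
$A=\{\omega:\sup_B|\omega|\le2C_1R^d\}$ has probability at least $1/2$. By the
Cameron--Martin formula and symmetry,
$P\{\xi+b\varphi\in A\}\ge\frac12\exp(-Cb^2R^d)$. For $b=(a+2C_1R^d)/c$ this event
implies $\xi\le-a$ on $B$.\fin

\stm{Lemma 3} {\it Let $u$ be a barrier supported in a finite set $\Lambda$, and
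let $\mu=\mu_u$ be the law of $(\xi(y))_{y\in\Lambda}$ given $\xi\le u$. Let
$F,G:\R^\Lambda\to\R$ be $1$-Lipschitz for the maximum norm. Then
\begin{equation}\label{conc}
\mu\{F-E_\mu F\ge r\}\le e^{-r^2/(2K_0)},\qquad r\ge0 .
\end{equation}
If $F$ depends only on the coordinates in $Q_z$, and $G$ only on those in
$Q_{z'}$, then}
\begin{equation}\label{cov}
|\Cov_\mu(F,G)|\le\tfrac92K_0\,e^{-\gamma(|z-z'|-1)} .
\end{equation}

\prf{Proof} We first regularize. By mollification, $F$ and $G$ may be taken
smooth, with gradients of $\ell^1$-norm at most $1$. Replace $K$ by $K+\delta I$
and $K_0$ by $K_0+\delta$. This preserves (\ref{key}), because $K^\rho-K$ is
unchanged and the norms increase. Replace the indicator of $\{\omega\le u\}$ by
$\exp(-\sum_yV_y(\omega_y))$, with $V_y(r)=nV(r-u(y))$. Here $V$ is smooth and
convex, zero on $[-\infty,0]$, positive on $(0,\infty)$ and affine near $+\infty$.
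Letting $\delta\to0$ and then $n\to\infty$ recovers $\mu$, together with the
moments and Laplace transforms of Lipschitz functions. Thus we may assume that
$\mu$ has density proportional to $e^{-U}$, where
\[
U(\omega)=\tfrac12\langle\omega,K^{-1}\omega\rangle+\sum_yV_y(\omega_y).
\]

In the coordinates $K^{-1/2}\omega$, the Hessian of $U$ is at least the identity
and $F$ is $\sqrt{K_0}$-Lipschitz for the Euclidean norm. The Bakry--\'Emery
criterion and Herbst's argument \cite[Chapter 5]{Le} give
$E_\mu e^{b(F-E_\mu F)}\le e^{b^2K_0/2}$ for all real $b$. This implies
(\ref{conc}).

By the Poincar\'e inequality for $\mu$ and the Lax--Milgram lemma, there is
$\phi\in H^1(\mu)$ such that
\begin{equation}\label{weak}
\Cov_\mu(\psi,G)=E_\mu\langle\nabla\psi,\nabla\phi\rangle
\qquad\text{for all }\psi\in H^1(\mu).
\end{equation}
By elliptic regularity $\phi$ is smooth and $\mathcal L\phi=G-E_\mu G$, where
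$\mathcal L=\sum_y(-\partial_y^2+\partial_yU\,\partial_y)$. Put
$W=\nabla\phi\in L^2(\mu)$. Differentiation gives the Helffer--Sj\"ostrand
equation
\[
\mathcal LW_y+(K^{-1}W)_y+V_y''W_y=\partial_yG,\qquad y\in\Lambda .
\]
Multiply it by $\chi^2W_y$, where $0\le\chi\le1$ is a smooth cutoff with compact
support, and integrate. We have $V_y''\ge0$ and
\[
E_\mu[\chi^2W_y\mathcal LW_y]=E_\mu|\nabla(\chi W_y)|_2^2-E_\mu[W_y^2|\nabla\chi|_2^2].
\]
Letting $\chi\to1$ with $\nabla\chi\to0$ uniformly, we obtain for each $y$
\[
E_\mu[W_y(K^{-1}W)_y]\le E_\mu[W_y\,\partial_yG].
\]
Multiply by $\rho_y^2$ and sum over $y$. The vector $m=\rho K^{-1}W$ satisfies
$\rho W=K^\rho m$. Hence, by (\ref{key}),
\[
\tfrac12E_\mu\|m\|^2\le E_\mu\langle m,K^\rho m\rangle
\le E_\mu\langle\rho\nabla G,K^\rho m\rangle
\le\tfrac32E_\mu\big[\|\rho\nabla G\|\,\|m\|\big].
\]
It follows that $(E_\mu\|m\|^2)^{1/2}\le3\sqrt{K_0}\sup_{Q_{z'}}\rho_y$. By
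(\ref{weak}) and (\ref{key}) again,
\[
|\Cov_\mu(F,G)|=|E_\mu\langle\rho^{-1}\nabla F,K^\rho m\rangle|
\le\tfrac92K_0\,\sup_{Q_z}\rho_y^{-1}\,\sup_{Q_{z'}}\rho_y .
\]
Choosing $\eta$ with $|\eta|=\gamma$ and $\eta\cdot(z-z')=\gamma|z-z'|$ gives
(\ref{cov}).\fin

\prf{Proof of Proposition 1} Until Step~4 all barriers are supported in a fixed
finite set $\Lambda$. For $a\ge1$ define
\[
N(a)=1+\sup\{\Phi(v\mid u):\ u,v\in\cB_a,\ v\text{ supported in one cell}\}.
\]
This function is nondecreasing, and $N(a)\le C_\Lambda a^2$ by Lemma~2. We must
bound it independently of $\Lambda$. In Steps 1 and 2 the constants depend on
neither $a$ nor $\Lambda$.

For $u,v$ as in this definition, with $v\not\equiv\infty$, let
$M_v=\max_y(\xi(y)-v(y))$. Since $\mu_u\{M_v\le0\}\ge e^{-N(a)}$, inequality
(\ref{conc}) for $-M_v$ shows that $E_{\mu_u}M_v\le\sqrt{2K_0N(a)}$. Therefore
\begin{equation}\label{tail}
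\mu_u\big\{M_v>\sqrt{2K_0N(a)}+r\big\}\le e^{-r^2/(2K_0)},\qquad r\ge0 .
\end{equation}

\stp{Step 1: interaction of two cells}
Let $u,v,v'\in\cB_a$, with $v$ supported in $Q_z$ and $v'$ in $Q_{z'}$. Put
$N=N(a+1)$. We claim that
\begin{equation}\label{two}
|\Phi(v\mid u\wedge v')-\Phi(v\mid u)|\le CN^4e^{-\gamma|z-z'|/3}.
\end{equation}
We may assume that $v,v'\not\equiv\infty$. For $r,r'\in[-1,\infty]$ let
\[
\psi(r,r')=\Phi\big(u\wedge(v+r)\wedge(v'+r')\big).
\]
In each variable $\psi$ is nonincreasing, and it is convex because Gaussian
measures are log-concave. So for $0\le r<\infty$, $r'\ge0$ and $\delta>0$,
\begin{equation}\label{lip}
0\le\psi(r,r')-\psi(r+\delta,r')\le\delta\big(\psi(r-1,r')-\psi(r,r')\big)\le\delta N,
\end{equation}
and similarly in the second variable.

Divide $[0,\infty]$ at the points $0,1/N,\dots,J/N,\infty$, where
\[
J=\big\lceil N(\sqrt{2K_0N}+\sqrt{2K_0})\big\rceil\le CN^{3/2}.
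\]
The difference in (\ref{two}) is the mixed increment of $\psi$ over
$[0,\infty]^2$. It is the sum of the mixed increments over $(J+1)^2$ rectangles
$[r_1,r_2]\times[r_1',r_2']$. For one such rectangle, let $\mu$ be the law
conditioned on $\xi\le u\wedge(v+r_2)\wedge(v'+r_2')$, and put
$A=\{M_v\le r_1\}$, $A'=\{M_{v'}\le r_1'\}$. The mixed increment equals
\begin{equation}\label{inc}
-\log\frac{\mu(A\cap A')}{\mu(A)\mu(A')} .
\end{equation}
We have $\mu(A)\ge1/e$, by (\ref{lip}) if $r_2<\infty$ and by (\ref{tail}) if
$r_2=\infty$. Likewise $\mu(A')\ge1/e$.

By (\ref{lip}), $\mu\{r_1<M_v\le r_1+\delta\}\le1-e^{-\delta N}\le\delta N$. So
${\bf1}_A$ is within $\delta N$ in $L^1(\mu)$ of the $\delta^{-1}$-Lipschitz
function $\min(1,(r_1+\delta-M_v)_+/\delta)$. The same holds for $A'$. Take
$\delta=e^{-\gamma|z-z'|/3}$. Then (\ref{cov}) gives
\[
|\mu(A\cap A')-\mu(A)\mu(A')|\le2\delta N+C\delta^{-2}e^{-\gamma|z-z'|}\le C_1N\delta .
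\]
If $C_1N\delta\le e^{-2}/2$, each increment (\ref{inc}) has modulus at most
$2e^2C_1N\delta$, and summation gives (\ref{two}). Otherwise the left side of
(\ref{two}) is at most $N\le2e^2C_1N^2\delta$. This proves the claim.

\stp{Step 2: a uniform bound on $N(a)$}
Let $u^R$ be the restriction of $u$ to the cells with $|z'-z|\le R$, where
$R\ge1$. Add the other cells one at a time and use (\ref{two}). This gives
\begin{equation}\label{trunc}
|\Phi(v\mid u)-\Phi(v\mid u^R)|\le CN(a+1)^4e^{-\gamma R/4}.
\end{equation}
By Lemma~2, $\Phi(v\mid u^R)\le\Phi(v\wedge u^R)\le Ca^2R^{3d}$. Choosing
$R=1+16\gamma^{-1}\log N(a+1)$, we get
\[
N(a)\le Ca^2\big(1+\log N(a+1)\big)^{3d}\le C_2a^2N(a+1)^{1/2}.
\]
The number $N_*=\sup_{a\ge1}N(a)/a^4$ is finite because $N(a)\le C_\Lambda a^2$.
The last display gives $N_*\le4C_2N_*^{1/2}$. Hence
\begin{equation}\label{N}
N(a)\le16C_2^2a^4\qquad\text{for every }\Lambda .
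\end{equation}

\stp{Step 3: assertions {\rm(a)} and {\rm(b)}}
Constants may now depend on $a$. Let $v_0$ equal $0$ on the support of $v$ and
$\infty$ elsewhere. Then $\Phi(v\mid u)\le-\log\mu_u\{M_{v_0}\le\inf v\}$. So (a)
follows from (\ref{tail}) and (\ref{N}) when $\inf v$ exceeds a large constant,
and from (\ref{N}) otherwise.

For (b), inequalities (\ref{trunc}) and (\ref{N}) allow us to replace $u,u'$ by
$u^R,u'^R$ at a cost $Ce^{-\gamma R/4}$. Suppose $w,w'\in\cB_a$ are $\delta$-close
and supported in $(2R+1)^d$ cells. By convexity in the level,
\[
\Phi(w)-\Phi(w')\le\Phi(w)-\Phi(w+\delta)\le\delta\,\Phi(w-1)\le\delta(2R+1)^dN(a+1).
\]
The same bound holds with $w,w'$ interchanged. Applying it to the pairs
$(u^R,u'^R)$ and $(u^R\wedge v,u'^R\wedge v')$ proves (b).

\stp{Step 4: arbitrary supports}
The space $C(X)$ is separable and metrizable. So for any barrier $u$ the closed set
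$\{\omega\le u\}$ is the intersection of countably many of the sets
$\{\omega(y)\le u(y)\}$. Given $u,u',v,v'$, we can therefore choose increasing
finite sets $\Lambda_n$ along which the values of $\Phi$ for the restricted
barriers converge to those in (a) and (b). Restriction preserves
$\delta$-closeness and does not decrease $\inf v$. Since the constants do not
depend on $\Lambda_n$, both assertions pass to the limit.\fin

\section{Fractional Brownian sheet}

\stm{Theorem 2} {\it Let $x$ be the fractional Brownian sheet {\rm(\ref{sheet})},
with any $d\ge1$ and $H\in(0,1)^d$. Each of the following statements holds with
some $\varepsilon>0$.

{\rm1.} Let $\Delta=\prod_i[-c_i^-,c_i^+]$, where $c_i^-\ge0$ and $c_i^+>0$. There
is a polynomial $\cP$ of degree $d$, with leading coefficient $\theta>0$, such that
\[
P\{x(s)\le1,\ s\in T\cdot\Delta\}=e^{-\cP(\log T)}\big(1+O(T^{-\varepsilon})\big).
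\]

{\rm2.} Let $\Delta_a=\{s\in[0,1]^d:s_i\ge as_j\text{ for all }i,j\}$, where
$0<a\le1$. There are $C_a,\theta_a\in(0,\infty)$ such that
\[
P\{x(s)\le1,\ s\in T\cdot\Delta_a\}=C_aT^{-\theta_a}\big(1+O(T^{-\varepsilon})\big).
\]

{\rm3.} Let $\xi(t)=e^{-H\cdot t}x(e^{t_1},\dots,e^{t_d})$. There is
$\kappa_H\in(0,\infty)$ such that, for every $d$-dimensional compact convex
polytope $\Pi$,
\[
P\{\xi(t)\le0,\ t\in L\cdot\Pi\}=e^{-\cP_\Pi(L)}\big(1+O(e^{-\varepsilon L})\big),
\]
where $\cP_\Pi$ is a polynomial with leading term
$\kappa_H\operatorname{vol}(\Pi)L^d$. For $\Delta=[0,1]^d$ the coefficient in
part~{\rm1} is}
\begin{equation}\label{theta}
\theta=\kappa_H\,\frac{(H_1+\dots+H_d)^d}{d!\,H_1\cdots H_d}.
\end{equation}

\stp{Remarks} Keeping only the leading terms of the logarithms, one recovers the
limits found in \cite{M08,M21}. In particular, (\ref{theta}) is contained in
\cite{M21}. The inequalities in the events may be made strict. Indeed, the
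distribution function of the maximum is log-concave, hence continuous in the
interior of the set where it is positive. It is positive on $(0,\infty)$ for $x$,
by the theorem and scaling, and on $\R$ for $\xi$, by Lemma~2.

\prf{Proof} We first check regularity in each coordinate. It takes no more work to
treat fractional Brownian motion $b_H(s)$, $s\in\R^n$, with a scalar index $H$.
This is the centered Gaussian field with $b_H(0)=0$ and
$E(b_H(s)-b_H(s'))^2=|s-s'|_2^{2H}$.

\stm{Lemma 4} {\it For $0<H<1$ and $n\ge1$, the field $e^{-Ht}b_H(e^t\sigma)$ is
regular on $\R\times S^{n-1}$, where $S^0=\{-1,1\}$.}

\prf{Proof of Lemma 4} We use the spectral representation
\[
Eb_H(s)b_H(s')=c\int_{\R^n}(e^{is\cdot k}-1)(e^{-is'\cdot k}-1)\,|k|_2^{-2H-n}\,dk
\]
and the expansion of a plane wave,
\[
e^{ir\sigma\cdot\omega}=c_n\sum_{l,m}i^lj_l(r)Y_{lm}(\sigma)Y_{lm}(\omega),\qquad
j_l(r)=r^{1-n/2}J_{l+n/2-1}(r).
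\]
Here $J_\nu$ is the Bessel function, and the $Y_{lm}$ are real spherical harmonics
of degree $l$, orthonormal for the uniform probability measure. The harmonic of
degree $0$ is $1$. For $n=1$ the only harmonics are $1$ and $\sigma$, and the
expansion is Euler's formula.

Integrating in polar coordinates, we find that the field in the lemma has
covariance
\[
c\sum_{l,m}Y_{lm}(\sigma)Y_{lm}(\sigma')\int_\R\phi_l(t+\tau)\phi_l(t'+\tau)\,d\tau,
\qquad\phi_l(\tau)=e^{-H\tau}\big(j_l(e^\tau)-j_l(0)\big).
\]
Each $\phi_l$ lies in $L^1\cap L^2$. Its Fourier transform is the value at
$w=-H+i\lambda$ of Weber's integral \cite[\S13.24]{Wa},
\[
\int_0^\infty r^{w-1}\big(j_l(r)-j_l(0)\big)\,dr
=2^{w-n/2}\,\frac{\Gamma((l+w)/2)}{\Gamma((l+n-w)/2)},\qquad-1<\operatorname{Re}w<0 .
\]
For $l\ge1$ one has $j_l(0)=0$. For $l=0$ the subtraction continues the classical
formula analytically past the pole $w=0$. Thus (\ref{K}) holds with the densities
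$f_l(\zeta)=c\,G_l(i\zeta/2)G_l(-i\zeta/2)$, where
\[
G_l(w)=\frac{\Gamma(A+w)}{\Gamma(B+w)},\qquad A=\frac{l-H}2,\quad B=\frac{l+n+H}2 .
\]
Let $|\operatorname{Re}w|<\min(H,1-H)/4$. For all integers $k\ge0$, both
$|A+k+w|$ and $|B+k+w|$ are at least $|A+k|/2>0$. So $G_l$ has no zeros or poles
in this strip. The series for the digamma function gives
\[
\Big|\frac{G_l'(w)}{G_l(w)}\Big|
=\Big|\sum_{k\ge0}\frac{B-A}{(A+k+w)(B+k+w)}\Big|
\le16\Big(\frac n2+H\Big)\sum_{j\ge0}\frac1{(j-H)^2}.
\]
This bound does not depend on $l$, which proves (\ref{reg}).\fin

We return to Theorem~2. By Lemma~4 with $n=1$ and the product form of
(\ref{sheet}), the field
\[
\xi(t,\sigma)=e^{-H\cdot t}x(\sigma_1e^{t_1},\dots,\sigma_de^{t_d})
\]
is regular on $\R^d\times S$ for every nonempty $S\subset\{-1,1\}^d$. Put
$L=\log T$ and $\ell=0$.

Consider part 1. A dilation of $\Delta$ only shifts $L$ by a constant, so we may
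assume that all nonzero $c_i^\pm$ are at least $1$. Let $S$ consist of the
$\sigma$ with $c_i^{\sigma_i}>0$ for all $i$. Since $x$ vanishes on the coordinate
hyperplanes, the event in question is
\[
\xi(t,\sigma)\le e^{-H\cdot t}\qquad\text{whenever }
t_i-L\le\log c_i^{\sigma_i}\text{ for all }i .
\]
This is the event $\{\xi\le u_L\}$ for the simplex
\[
\Pi_H=\{t:\ -H\cdot t\le0,\ t_1\le1,\dots,t_d\le1\}.
\]
The first inequality has the profile $e^r$, and the inequality $t_i\le1$ has the
wall at $\log c_i^{\sigma_i}$. Theorem~1 with $k=d$ proves part 1.

For part 2 take $c_i^-=0$ and $c_i^+=1$, so that $S$ is a point. Add the
inequalities $t_j-t_i\le0$, $i\ne j$, each with the wall at $\log(1/a)$. The
polytope becomes the segment from $0$ to $(1,\dots,1)$, and Theorem~1 applies with
$k=1$.

Part 3 is Theorem~1 with $S$ a point and all profiles equal to the wall at $0$.
Formula (\ref{theta}) follows because $\kappa$ does not depend on the profiles and
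$\operatorname{vol}\Pi_H=(\sum H_i)^d/(d!\prod H_i)$.\fin

Lemma~4 also gives the exact asymptotics for $b_H$ itself.

\stm{Proposition 2} {\it Let $\mathcal K\ne\{0\}$ be a closed cone in $\R^n$ with
vertex $0$. Let $\Delta\subset\mathcal K$ be compact and contain a neighborhood of
$0$ in $\mathcal K$. For every $0<H<1$ there are
$C,\theta,\varepsilon\in(0,\infty)$ such that
\[
P\{b_H(s)\le1,\ s\in T\cdot\Delta\}=CT^{-\theta}\big(1+O(T^{-\varepsilon})\big).
\]
The exponent depends only on $H$ and $\mathcal K$. It equals $1-H$ for
$\Delta=[0,1]\subset\R$, and $n$ for $\mathcal K=\R^n$.}

\prf{Proof} After a dilation, $\Delta$ contains $\mathcal K\cap\{|s|_2\le1\}$.
Restrict the field of Lemma~4 to $S=\mathcal K\cap S^{n-1}$. Apply Theorem~1 with
$L=\log T$, $\ell=0$ and $\Pi=\{-Ht\le0,\ t\le1\}=[0,1]$. The first profile is
$e^r$. The second equals $0$ if $e^r\sigma\in\Delta$ and $\infty$ otherwise. This
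gives the formula with $\theta=\kappa$. The two values of $\theta$ are Molchan's
\cite{M99}: he proved that $p_T=T^{-(1-H)+o(1)}$ for $\Delta=[0,1]$, and that
$p_T=T^{-n+o(1)}$ for a bounded domain containing a neighborhood of $0$.\fin

\section{Integrated fractional Brownian motion}

Let $x_H(s)=\int_0^sb_H(r)\,dr$, $s\in\R$. On $[-T,T]$ it is known that
$p_T=T^{-(1-H)+o(1)}$ \cite{M17}. On $[0,T]$ the exponent $\theta_0(H)$ exists,
and $\theta_0(1/2)=1/4$ \cite{Si}. We do not determine its other values; see
\cite{AK,M25} for estimates and for the status of the hypothesis
$\theta_0=H(1-H)$. On the basis of simulations, the asymptotics
\[
P\{x_H(s)<0,\ 1\le s\le T\}\sim cT^{-\theta_0}(\log T)^{\alpha(H)},\qquad
\alpha(H)=-\alpha(1-H),
\]
was proposed in \cite[Section 4]{M08}, with $\alpha$ distinguishing the cases
$H<1/2$ and $H>1/2$. The next statement shows that $\alpha$ is identically zero.

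\stm{Proposition 3} {\it For every $0<H<1$ there are
$C_1,C_2,C_3,\theta_0,\varepsilon\in(0,\infty)$ such that}
\begin{align*}
P\{x_H(s)\le1,\ 0\le s\le T\}&=C_1T^{-\theta_0}\big(1+O(T^{-\varepsilon})\big),\\
P\{x_H(s)<0,\ 1\le s\le T\}&=C_2T^{-\theta_0}\big(1+O(T^{-\varepsilon})\big),\\
P\{x_H(s)\le1,\ |s|\le T\}&=C_3T^{-(1-H)}\big(1+O(T^{-\varepsilon})\big).
\end{align*}

\prf{Proof} Let $\xi(t,\sigma)$, $\sigma=\pm1$, be the field of Lemma~4 with
$n=1$. Its covariance has two terms, with coefficients $1$ and $\sigma$ and
densities $f_0$ and $f_1$. The dual field of $x_H$ is
\[
\widetilde\xi(t,\sigma)=e^{-(1+H)t}x_H(\sigma e^t)
=\sigma\int_{-\infty}^te^{-(1+H)(t-\tau)}\xi(\tau,\sigma)\,d\tau .
\]
Its covariance has the form (\ref{K}). The coefficient $1$ now goes with the
density $f_1(\lambda)/((1+H)^2+\lambda^2)$, and the coefficient $\sigma$ with
$f_0(\lambda)/((1+H)^2+\lambda^2)$. For $|\operatorname{Im}\zeta|\le1/2$ the
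function $(1+H)^2+\zeta^2$ has no zeros and has a bounded logarithmic derivative.
Hence $\widetilde\xi$ is regular.

Apply Theorem~1 with $L=\log T$, $\ell=0$ and
$\Pi=\{-(1+H)t\le0,\ t\le1\}=[0,1]$, giving the inequality $t\le1$ the wall at
$0$. With $S=\{1\}$ and the profile $e^r$ for the first inequality, we get the
first formula. With $S=\{1\}$ and the wall at $0$ we get the second, where the
strict inequality is allowed by the remarks after Theorem~2. In both cases the
exponent is the same number $\kappa$. With $S=\{-1,1\}$ and the profile $e^r$ we
get the third formula with some exponent, which equals $1-H$ by \cite{M17}.\fin

\end{document}
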